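# Global curvature estimates for prescribed curvature equations of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the global curvature estimate for closed star-shaped $k$-convex hypersurfaces in $\mathbb R^{n+1}$ satisfying $\sigma_k(\kappa)=f(X,\nu)$, for all $k$ and $n$ and every positive $C^2$ function $f$. We also prove the global-to-boundary estimate for $\sigma_k(D^2u)=f(x,u,Du)$. This answers two questions of Guan, Li and Li, which were open for $3\le k<n/2$. The proof applies to every symmetric elliptic hyperbolic polynomial. In particular, it solves Dong's Dirichlet problem for $p$-convex hypersurfaces in the remaining range $1<p<n/2$. The main step is a $C^{1,\alpha}$ estimate that requires only two-sided bounds on the curvature function. We prove it using mean curvature flow.

## 1. Introduction

Let $n\ge2$. For a hypersurface $M\subset\mathbb R^{n+1}$, write $X$ for the position vector, $\nu$ for the outer unit normal, $h$ for the Weingarten map and $\kappa$ for the vector of principal curvatures.

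### Previous results

Guan, Li and Li [GLL, Remark 3.5] asked whether a $C^1$ bound implies a curvature bound for closed $k$-convex solutions of
$$\sigma_k(\kappa)=f(X,\nu)>0. \tag{1.1}$$
They also asked the corresponding global-to-boundary question for $\sigma_k(D^2u)=f(x,u,Du)$.

The case $k=1$ is classical. Caffarelli, Nirenberg and Spruck treated $k=n$ in [CNS1], and $f=f(X)$ in [CNS2]. Guan, Ren and Wang [GRW] settled $k=2$, and all $k$ for convex solutions. They also showed that the estimate is false for the quotients $\sigma_k/\sigma_l$. Ren and Wang [RW1, RW2] settled $k=n-1$ and $k=n-2$. The best results to date are those of Yan [Ya], for $k\ge n/2$, and independently Yang [Yg], for $k>n/2$. The range $3\le k<n/2$ remained open.

The same threshold appears for $p$-convex solutions of
$$\prod_{i_1<\dots<i_p}(\kappa_{i_1}+\dots+\kappa_{i_p})=f(X,\nu). \tag{1.2}$$
Chu and Jiao [CJ] and Jiao and Sun [JS] treated $p=n-1$. Dong [D1, D2] treated $p\ge n/2$, and posed the range $1<p<n/2$ as a problem [D2, Remark 1.3].

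We remove both thresholds.

### New results

Let $\mathbf 1=(1,\dots,1)$. Consider a symmetric homogeneous polynomial $P$ of degree $N$ on $\mathbb R^n$ such that
$$P(\kappa+s\mathbf 1)=\prod_{a=1}^N\big(s+\mu_a(\kappa)\big)\quad\text{with all }\mu_a(\kappa)\text{ real}.$$
Put $\Gamma=\{\kappa:\mu_a(\kappa)>0\text{ for all }a\}$. We call $P$ a *Gårding polynomial* if $\Gamma$ contains the open positive orthant and $\Gamma\neq\{\sigma_1>0\}$. The last condition excludes only the quasilinear case $P=(\sigma_1/n)^N$.

Up to constant factors, the operators in (1.1) for $2\le k\le n$ and in (1.2) for $1\le p\le n-1$ are Gårding polynomials. We fix a Gårding polynomial $P$ throughout.

A hypersurface is *admissible* if $\kappa\in\Gamma$ everywhere. It is *$R$-star-shaped* if it is a radial graph over $\mathbb S^n$ with $|X|\le R$ and $\langle X,\nu\rangle\ge1/R$.

**Theorem 1.** *Let $M$ be a $C^4$, admissible, $R$-star-shaped hypersurface with $P(\kappa)=f(X,\nu)$, where $f$ is positive and $C^2$ near $\{(X,\nu(X)):X\in M\}$. Then*
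$$\max_M|h|\le C\big(n,P,R,\inf f,\|f\|_{C^2}\big).$$

For a function $u$, let $h[u]$ denote **either** the Hessian $D^2u$ **or** the Weingarten matrix of its graph,
$$(1+|Du|^2)^{-1/2}\,g^{-1/2}D^2u\,g^{-1/2},\qquad g=I+Du\otimes Du.$$
Call $u$ admissible if the eigenvalues of $h[u]$ lie in $\Gamma$. Theorems 2 and 3(ii) hold for both choices.

**Theorem 2.** *Let $\Omega\subset\mathbb R^n$ be a smooth bounded domain. Let $u\in C^4(\Omega)\cap C^2(\bar\Omega)$ be an admissible solution of $P(h[u])=f(x,u,Du)$, where $f$ is positive and $C^2$. Then $\sup_\Omega|D^2u|$ is bounded in terms of $n$, $P$, $\Omega$, $\inf f$, $\|f\|_{C^2}$, $\|u\|_{C^1}$ and $\sup_{\partial\Omega}|D^2u|$.*

Both theorems rest on the following analogue of Caffarelli's $C^{1,\alpha}$ theorem for the Monge–Ampère equation [Ca]. It uses no modulus of continuity of the right-hand side.

**Theorem 3.** *Let $0<\lambda\le\Lambda$.*

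*(i) If $M$ is $C^2$, admissible and $R$-star-shaped, and $\lambda\le P(\kappa)\le\Lambda$, then $[\nu]_{C^\alpha(M)}\le C$. Here $\alpha>0$ and $C$ depend only on $n,P,R,\lambda,\Lambda$.*

*(ii) Let $\Omega$ be a smooth bounded domain and let $u\in C^2(\bar\Omega)$ be admissible, with $\lambda\le P(h[u])\le\Lambda$ and $\|u\|_{C^1}+\sup_{\partial\Omega}|D^2u|\le L$. Then $[Du]_{C^\alpha(\bar\Omega)}\le C$. Here $\alpha>0$ and $C$ depend only on $n,P,\Omega,L,\lambda,\Lambda$.*

The constants come from a compactness argument and are not explicit. Some global hypothesis is needed, because for $\sigma_k$ with $k\ge3$ there is no purely interior second derivative estimate [U].

We obtain two existence theorems.

**Corollary 4.** *Let $0<r_1<r_2$, and let $f>0$ be smooth on $\{r_1\le|X|\le r_2\}\times\mathbb S^n$. Assume that, for all $\xi,\nu\in\mathbb S^n$,*
$$f(r_1\xi,\xi)\ge r_1^{-N},\qquad f(r_2\xi,\xi)\le r_2^{-N},\qquad \partial_\rho\big(\rho^Nf(\rho\xi,\nu)\big)\le0 .$$
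*Then $P(\kappa)=f(X,\nu)$ has a smooth, closed, admissible, star-shaped solution in $\{r_1\le|X|\le r_2\}$.*

**Corollary 5.** *Let $1\le p\le n-1$, and let $\Omega$ be a smooth bounded domain whose boundary has positive principal curvatures. Let $f(x,z,\nu)>0$ be smooth on $\bar\Omega\times\mathbb R\times\mathbb S^n$, with $f_z\ge0$. Suppose that equation (1.2) for graphs has an admissible subsolution $\underline u\in C^2(\bar\Omega)$ vanishing on $\partial\Omega$. Then it has a unique admissible solution $u\in C^\infty(\bar\Omega)$ vanishing on $\partial\Omega$.*

### Method

The proofs in [RW1, RW2, Ya, Yg] control third derivatives through refined concavity inequalities. We show instead that ordinary concavity suffices once $\nu$ has a uniform modulus of continuity (Section 6). Equicontinuity is used in a related way, one derivative lower, for complex Hessian equations in [HZZ].

To obtain the modulus, we move $M$ by mean curvature flow. We then blow up at the point and time where the suitably normalized displacement is largest. At that point a touching argument bounds $P$ from above, while the flow preserves the lower bound for $P$. These two bounds force the limit to be a self-similar flow out of a convex cone. Through Huisken's monotonicity formula, they also give a reverse Hölder inequality for the curvature, which no such flow satisfies.

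## 2. Algebraic preliminaries

We identify symmetric functions and subsets of $\mathbb R^n$ with the corresponding $O(n)$-invariant functions and sets of symmetric matrices. This preserves convexity [Da].

By Gårding's theorem [G], $\Gamma$ is a convex cone and is the component of $\{P\ne0\}$ containing $\mathbf 1$. Moreover, $s\mapsto P(\xi+s\kappa)$ has only real roots whenever $\kappa\in\Gamma$ and $\xi\in\mathbb R^n$.

Set $S_l=\sigma_l(\mu_1,\dots,\mu_N)$. This is a symmetric homogeneous polynomial of degree $l$ in $\kappa$. We have $S_0=1$ and $S_N=P$, and $S_1$ is a positive multiple of $\sigma_1$.

A symmetric concave function of $(\mu_1,\dots,\mu_N)$ is concave in $\kappa$ [BGLS, Theorem 3.9]. Also, $\sigma_l/\sigma_{l-1}$ is concave on the positive orthant [ML]. Hence
$$q_l=S_l/S_{l-1}\ \text{ is positive and concave on }\Gamma\qquad(1\le l\le N).$$
It follows that $S_l^{1/l}=(q_1\cdots q_l)^{1/l}$ is concave on $\Gamma$. It also follows that, for $1\le r<N$, the function
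$$\Phi_r=(S_r/P)^{1/(2r)}=(q_{r+1}\cdots q_N)^{-1/(2r)} \tag{2.1}$$
is log-convex, hence convex, on $\Gamma$. It is homogeneous of negative degree.

Put $F=P^{1/N}$, $F_i=\partial F/\partial\kappa_i$ and $\mathcal F=\sum_iF_i$. Concavity and homogeneity give
$$DF(\kappa)\cdot\xi\ge F(\xi)\qquad(\kappa\in\Gamma,\ \xi\in\bar\Gamma). \tag{2.2}$$
Thus $F$ and $P$ are monotone on $\Gamma$, and $\mathcal F\ge1$. By concavity and symmetry, $\kappa_1\ge\dots\ge\kappa_n$ implies $F_1\le\dots\le F_n$.

Let $E_l=(1,\dots,1,0,\dots,0)$, with $l$ ones.

**Lemma 2.1.**

(a) *$|\kappa|\le C\sigma_1(\kappa)$ on $\bar\Gamma$.*

(b) *$F_i\ge F/(N\sigma_1)$ on $\Gamma$, for every $i$.*

(c) *If some $\kappa\in\bar\Gamma$ has a negative entry and at most $l$ positive entries, then $E_l\in\Gamma$.*

(d) *There is $\theta>0$ such that $F_i(\kappa)\ge\theta\mathcal F(\kappa)$ whenever $\kappa\in\Gamma$ and $\kappa_i<0$.*

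(e) *Let $m\ge1$. Suppose that some nonnegative vector with exactly $m$ positive entries has exactly $r$ nonzero $\mu_a$, and that $r<N$. Then $r\ge m$, and*
$$0\le S_r(\kappa)\le C\,\kappa_1\cdots\kappa_m\,\sigma_1(\kappa)^{r-m}\quad\text{for all }\kappa=(\kappa_1,\dots,\kappa_m,0,\dots,0)\ge0 .$$

*Proof.* (a) Averaging over permutations shows that $\sigma_1>0$ on $\Gamma$. The convex cone $\bar\Gamma\cap\{\sigma_1=0\}$ contains all permutations of each of its elements, and these sum to zero. So it is a permutation-invariant linear subspace of $\{\sigma_1=0\}$. It is not the whole hyperplane, because $\Gamma\ne\{\sigma_1>0\}$. By irreducibility it is $\{0\}$, and (a) follows by compactness.

(b) The polynomial $t\mapsto P(\kappa-te_i)$ has only real roots. It has none in $(-\infty,0]$. It has one in $(0,\sigma_1(\kappa)]$, since $\kappa-\sigma_1(\kappa)e_i\notin\Gamma$. The sum of the reciprocals of the roots is $\partial_iP/P$, so $\partial_iP/P\ge1/\sigma_1$.

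(c) We may assume that exactly the first $l$ entries are positive. Averaging the other entries gives $(\kappa_1,\dots,\kappa_l,-c,\dots,-c)\in\bar\Gamma$ with $c>0$. Adding a suitable positive vector gives a positive multiple of $E_l$. Now use $\bar\Gamma+\Gamma\subset\Gamma$.

(d) Let $l$ be minimal with $E_l\in\Gamma$, and fix $c>0$ with $E_l-c\mathbf 1\in\Gamma$. Order $\kappa$ decreasingly. By (2.2), $lF_l\ge F_1+\dots+F_l\ge c\mathcal F$. If $\kappa_i<0$, then $i>l$ by (c), so $F_i\ge F_l$.

(e) The number of vanishing $\mu_a(\kappa)$ is the order of vanishing of $P(\kappa+s\mathbf 1)$ at $s=0$. By monotonicity and homogeneity of $P$, the number of nonzero $\mu_a$ of a nonnegative vector therefore depends only on its number $l$ of positive entries. Call it $r_l$. It is nondecreasing in $l$, and $r_m=r$.

Suppose that $r_{m-1}=r$, and put $\kappa(\tau)=E_{m-1}+\tau e_m$. For $l>r$, the polynomial $S_l(\kappa(\tau))$ vanishes for $\tau>0$, hence for all $\tau$. So for small $\tau<0$, $N-r$ of the numbers $\mu_a(\kappa(\tau))$ are zero, and the other $r$ are positive by continuity. Thus $\kappa(\tau)\in\bar\Gamma$. By (c), $E_{m-1}\in\Gamma$, which means $r=N$. This is a contradiction.

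Hence $r_{m-1}<r$. The nonzero polynomial $S_r(\kappa_1,\dots,\kappa_m,0,\dots,0)$ therefore vanishes on every facet of the positive orthant of $\mathbb R^m$. So it is divisible by $\kappa_1\cdots\kappa_m$, which proves (e). ∎

## 3. Smoothing by mean curvature flow

To handle boundaries later, we prove a slightly stronger form of Theorem 3(i).

**Proposition 3.1.** *Let $K\ge0$ and $\delta>0$. Let $M$ be smooth and $R$-star-shaped, and put $\Sigma=\{X\in M:|h|>K\}$. Assume that*
$$h\in\Gamma\ \text{ and }\ \lambda\le P(h)\le\Lambda\quad\text{at every point within distance }\delta\text{ of }\Sigma. \tag{H}$$
*Then $[\nu]_{C^\alpha(M)}\le C$, where $\alpha>0$ and $C$ depend only on $n,P,R,\lambda,\Lambda,K,\delta$.*

Distances are Euclidean. Theorem 3(i) follows by taking $K=0$ and approximating $M$ in $C^2$. In Sections 3 and 4, the constants $c,C>0$ depend only on the data listed in the proposition.

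### The flow

Let $M_t$ be the mean curvature flow starting from $M$. Write $H=\operatorname{tr}h$, $\chi=\langle X,\nu\rangle$ and $\Box=\partial_t-\Delta$, where the time derivative follows the normal motion. The standard evolution equations are
$$\Box X=0,\qquad \Box|X|^2=-2n,\qquad \Box\chi=|h|^2\chi-2H,\qquad \Box h=|h|^2h .$$

Since $|h|^2\chi-2H\ge-n/\chi$, we have $\min\chi^2\ge R^{-2}-2nt$. So $M_t$ is $2R$-star-shaped for $t\le T:=1/(4nR^2)$. In particular, in balls of a fixed radius the flow is a graph with uniformly bounded gradient. By the interior estimates of Ecker and Huisken [EH2], the flow exists on $[0,T]$ and
$$|\nabla^lh|\le C_l\,t^{-(l+1)/2}\qquad(l\ge0). \tag{3.1}$$

### Correcting the non-admissible part

Choose a smooth function $\zeta_0:M\to[0,K+1]$ which vanishes where $\operatorname{dist}(\cdot,\Sigma)\le\delta/2$ and equals $K+1$ where $\operatorname{dist}(\cdot,\Sigma)\ge\delta$. Solve $\Box\zeta=|h|^2\zeta$ with initial value $\zeta_0$, and set
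$$\tilde h=h+\zeta I,\qquad\text{so that}\qquad\Box\tilde h=|h|^2\tilde h .$$
For Theorem 3(i) one simply has $\zeta\equiv0$.

For a smooth $O(n)$-invariant function $G$,
$$\Box G(\tilde h)=|h|^2\,DG(\tilde h)\cdot\tilde h-\sum_iD^2G(\tilde h)(\nabla_i\tilde h,\nabla_i\tilde h). \tag{3.2}$$
At $t=0$ we have $\tilde h\in\Gamma$ and $P(\tilde h)\ge\lambda_0:=\min(\lambda,1)$. The maximum principle, applied with $G=F$, shows that this persists. So on $[0,T]$,
$$\tilde h\in\Gamma,\qquad P(\tilde h)\ge\lambda_0,\qquad \Box\big(S_l(\tilde h)^{1/l}\big)\ge0,\qquad \Box\Phi_r(\tilde h)\le0 . \tag{3.3}$$

**Lemma 3.2.** *We have $0\le\zeta\le C$. If $X_0\in M$ and $\operatorname{dist}(X_0,\Sigma)\le\delta/4$, then*
$$\zeta(X,\tau)\le C\exp\Big(\frac{|X-X_0|-c}{\sqrt\tau}\Big)\qquad(X\in M_\tau,\ 0<\tau\le T).$$

*Proof.* The function $Z=\chi+2tH$, used by Smoczyk [Sm], solves $\Box Z=|h|^2Z$. So $Z\ge1/R$. By (3.1), $Z\le C$ and $|\nabla Z|\le Ct^{-1/2}$. The quotient $\eta=\zeta/Z$ solves
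$$\Box\eta=2\langle\nabla\log Z,\nabla\eta\rangle .$$
Hence $0\le\eta\le C$, which gives the first claim.

For $C_1$ large, the function
$$b=\sum_{e=\pm e_1,\dots,\pm e_{n+1}}\exp\frac{\langle X-X_0,e\rangle+C_1\sqrt t}{\sqrt\tau}$$
is a supersolution of the same equation for $0<t\le\tau$. Indeed,
$$\Box b-2\langle\nabla\log Z,\nabla b\rangle\ge\Big(\frac{C_1}{2\sqrt{t\tau}}-\frac1\tau-\frac C{\sqrt{t\tau}}\Big)b\ge0.$$
Since $\zeta_0=0$ on $B_{\delta/4}(X_0)$, we have $\eta\le Ce^{-c/\sqrt\tau}b$ at $t=0$. The same then holds at $t=\tau$. ∎

### Displacement controls regularity

Write $M_t=\{\rho(\xi,t)\xi:\xi\in\mathbb S^n\}$, so that $\partial_t\log\rho=-H/\chi$. Define
$$s(t)=\max_{\xi}\,\log\frac{\rho(\xi,0)}{\rho(\xi,t)} .$$
By (3.1), $s(t)\le C\sqrt t$. Any improvement of this exponent gives Hölder continuity of $\nu$.

**Lemma 3.3.** *Let $0<\alpha\le\frac12$ and $\Theta\ge1$. Suppose that*
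$$s(t)\le\Theta\,t^{(1+\alpha)/2}\quad\text{on }(0,T]. \tag{3.4}$$
*Then*
$$|\nabla^lh|\le C_l\,\Theta\,t^{(\alpha-1-l)/2}\qquad(l\ge0), \tag{3.5}$$
*with $C_l$ independent of $\alpha$ and $\Theta$. Moreover, $[\nu]_{C^\alpha(M)}\le C\Theta/\alpha$.*

*Proof.* For $t\ge T/4$, (3.5) follows from (3.1). Let $t\le T/4$.

The function $\tilde H=\operatorname{tr}\tilde h$ is a positive solution of $\Box\tilde H=|h|^2\tilde H$. By (3.1), after rescaling lengths by $t^{-1/2}$, the flow on $[t/2,4t]$ has bounded geometry of all orders. The parabolic Harnack inequality [L] gives $\tilde H(\xi,t)\le C\tilde H(\xi,t')$ for $t'\in[2t,3t]$. Therefore
$$t\,\tilde H(\xi,t)\le C\int_0^{3t}\frac{\tilde H}{\chi}(\xi,t')\,dt'\le C\big(s(3t)+Ct\big)\le C\Theta\,t^{(1+\alpha)/2}.$$
Lemma 2.1(a) and $\zeta\le C$ now give (3.5) for $l=0$. For $l\ge1$, apply interior estimates at scale $\sqrt t$ to $\Box h=|h|^2h$. Here we view this as a linear system for $h$ whose coefficients are controlled by (3.1).

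At fixed $\xi$ we have $|\partial_t\nu|\le|\nabla H|+C|h|^2\le C\Theta t^{\alpha/2-1}$, by (3.1) and (3.5). Thus
$$|\nu(\xi,0)-\nu(\xi',0)|\le C\Theta\big(\alpha^{-1}t^{\alpha/2}+t^{(\alpha-1)/2}|\xi-\xi'|\big).$$
Take $t=\min(|\xi-\xi'|^2,T)$. ∎

## 4. Proof of Proposition 3.1

By Lemma 3.3, it suffices to prove (3.4) for some $\alpha$ and $\Theta$ depending only on the data. Suppose that this fails. Then, with $\alpha_j=1/j$, there are hypersurfaces $M_j$ with the same data such that
$$\Theta_j:=\sup_{0<t\le T}\frac{s_j(t)}{t^{(1+\alpha_j)/2}}>j .$$
Each $M_j$ is smooth, so $s_j(t)=O(t)$ as $t\to0$. The supremum is therefore attained at some $t_j>0$. Since $s_j(t)\le C\sqrt t$, we have $t_j\to0$.

### Step 1. The blow-up limit

Rotate $M_j$ so that the maximum defining $s_j(t_j)$ is attained at $\xi=-e_{n+1}$. Let $X_j\in M_j$ and $Y_j\in M_{j,t_j}$ be the points on this ray. In a fixed half-cylinder around the ray, $M_{j,t}$ is a graph $x_{n+1}=V_j(x,t)$ with $|DV_j|\le C$. Put
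$$d_j=|Y_j-X_j|=(1+o(1))\,|X_j|\,\Theta_jt_j^{(1+\alpha_j)/2},$$
$$a_j=\frac{d_j}{\sqrt{t_j}},\qquad \varepsilon_j=\frac{t_j}{d_j},\qquad v_j=DV_j(0,t_j).$$
Then $a_j$ and $v_j$ are bounded, and $\varepsilon_j\to0$. Passing to a subsequence, $a_j\to a\ge0$ and $v_j\to v$. Define
$$w_j(x,t)=\frac{V_j(\sqrt{t_j}\,x,\,t_jt)-V_j(0,0)-\sqrt{t_j}\,v_j\cdot x}{d_j}.$$

By construction, $w_j(0,0)=0$, $w_j(0,1)=1$ and $Dw_j(0,1)=0$. The choice of $t_j$ gives $w_j(0,t)\le(1+o(1))\,t^{(1+\alpha_j)/2}$. By (3.1) and (3.5),
$$|D^lw_j|\le C_l\,t^{(1+\alpha_j-l)/2}\quad(l\ge2),\qquad|\partial_tw_j|\le Ct^{(\alpha_j-1)/2}.$$
So a subsequence converges to a function $w$, locally uniformly on $\mathbb R^n\times[0,\infty)$ and locally smoothly for $t>0$. With $g^{il}(z)=\delta_{il}-z_iz_l/(1+|z|^2)$, the limit satisfies
$$\partial_tw=g^{il}(v+aDw)\,w_{il},\qquad|v+aDw|\le C,\qquad|D^lw|\le C_lt^{(1-l)/2}\quad(l\ge2), \tag{4.1}$$
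$$w(0,0)=0,\qquad w(0,1)=1,\qquad w(0,t)\le\sqrt t\quad\text{for all }t>0. \tag{4.2}$$

By (4.1), $|\partial_tDw|\le C/t$. Integrate from $(x,t)$ to $(x,1+|x|^2)$, then to $(0,1+|x|^2)$, and then to $(0,1)$. This gives
$$|Dw(x,t)|\le C\big(|\log t|+\log(2+|x|)\big). \tag{4.3}$$
Since also $|\partial_tw|\le Ct^{-1/2}$, we have $w=o(|x|^2)$ at infinity, uniformly on bounded time intervals.

The comparison principle holds on $\mathbb R^n\times[0,1]$ for solutions of (4.1) with this growth. Indeed, the difference of two such solutions solves a linear uniformly parabolic equation with drift $O(t^{-1/2})$. The function $(1+|x|^2)e^{C\sqrt t}$ is a supersolution of that equation.

In particular, $w(\cdot,0)$ is not affine. Otherwise $w$ would be independent of $t\in[0,1]$, contrary to (4.2). It follows that
$$\operatorname{dist}(X_j,\Sigma_j)\le\delta/4\quad\text{for all large }j. \tag{4.4}$$
If this failed along a subsequence, we would have $|D^2w_j(\cdot,0)|\le CK\varepsilon_j\to0$ on compact sets.

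The flows rescaled by $t_j^{-1/2}$ converge to the flow $\mathcal N_t$ of graphs of $v\cdot x+aw(x,t)$. If $a=0$, this is a static plane. The tensors $\varepsilon_jh_j$ and $\varepsilon_j\tilde h_j$ both converge locally smoothly for $t>0$ to
$$W=(1+|v+aDw|^2)^{-1/2}\,g^{-1}D^2w,$$
where $g$ is the metric of $\mathcal N_t$. Thus $W\in\bar\Gamma$, and the Weingarten map of $\mathcal N_t$ is $aW$.

### Step 2. An upper bound for $P$ at the extremal point

We claim that
$$P\big(\tilde h_j(Y_j,t_j)\big)\le\Lambda+o(1). \tag{4.5}$$

At $(Y_j,t_j)$ we have $|\tilde h_j|\le Ct_j^{-1/2}$. By (4.4) and Lemma 3.2, we also have $\zeta_j\le Ce^{-c/\sqrt{t_j}}$ there. So $P$ varies by $o(1)$ on the segment from $\tilde h_j$ to $h_j$. Since $P(\tilde h_j)\ge\lambda_0$, this segment lies in $\Gamma$.

The dilated hypersurface $e^{-s_j(t_j)}M_j$ lies inside $M_{j,t_j}$ and touches it at $Y_j$. Hence
$$h_j(Y_j,t_j)\le e^{s_j(t_j)}h_j(X_j,0).$$
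By (H) and (4.4), $P(h_j(X_j,0))\le\Lambda$. Monotonicity of $P$ now gives (4.5).

Multiplying (4.5) by $\varepsilon_j^N$, we obtain
$$P(W(0,1))=0. \tag{4.6}$$

### Step 3. A reverse Hölder inequality

Let $d\gamma=e^{-|x|^2/4}dx$. We claim that for $1\le r<N$ and $0<t\le\frac12$,
$$S_r(W(0,1))^{1/(2r)}\le C\int_{\mathbb R^n}S_r(W(x,t))^{1/(2r)}\,d\gamma, \tag{4.7}$$
with $C$ independent of $t$.

By (3.3), $\Phi_r(\tilde h_j)$ is a positive subsolution of the heat equation along the flow. The weighted monotonicity formula [H, EH1] gives
$$\Phi_r(\tilde h_j)(Y_j,t_j)\le\int_{M_{j,t_jt}}\Phi_r(\tilde h_j)\,\frac{\exp\big(-|X-Y_j|^2/(4t_j(1-t))\big)}{(4\pi t_j(1-t))^{n/2}} .$$
Recall that $\Phi_r=(S_r/P)^{1/(2r)}$. Use (4.5) on the left and $P(\tilde h_j)\ge\lambda_0$ on the right, and multiply by $\varepsilon_j^{1/2}$. We obtain the same inequality for $S_r(\varepsilon_j\tilde h_j)^{1/(2r)}$ in place of $\Phi_r(\tilde h_j)$, with a constant factor $C$ on the right.

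By (3.5), $\varepsilon_j|\tilde h_j|\le Ct^{-1/2}$ on all of $M_{j,t_jt}$. The part outside the half-cylinder has bounded area and lies at distance at least $c$ from $Y_j$, so it contributes $o(1)$. On the rescaled graph, the weighted measure is at most $C\,d\gamma$. Dominated convergence gives (4.7).

### Step 4. The limit is convex and splits

We claim that for each $t_0\in(0,1]$, the function $w(\cdot,t_0)$ is convex and $\ker D^2w(x,t_0)$ does not depend on $x$. The use of concave quotients here follows Huisken and Sinestrari [HS].

In graph coordinates, $\Box$ acts on functions as $\partial_t-g^{il}\partial_i\partial_l$. By (3.3), $S_l(W)^{1/l}$ is thus a locally uniform limit of positive supersolutions of uniformly parabolic equations. The weak Harnack inequality [L] yields
$$S_l(W(x_0,t_0))=0\ \text{ for some }x_0\quad\Longrightarrow\quad S_l(W)\equiv0\ \text{ on }\mathbb R^n\times(0,t_0].$$
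Since $W\in\bar\Gamma$, all $\mu_a(W)$ are nonnegative. So the number $r=r(t_0)$ of nonzero $\mu_a(W(x,t_0))$ is independent of $x$. By (4.6), $r<N$. Moreover, $S_{r+1}(W)\equiv0$ for $t\le t_0$.

If $r=0$, then $W\equiv0$ for $t\le t_0$ by Lemma 2.1(a), and the claim holds. In that case $w$ is independent of $t\in[0,t_0]$. By (4.2) this cannot happen for $t_0=1$, so
$$1\le r(1)<N. \tag{4.8}$$

Now let $r\ge1$. The function $q=S_{r+1}/S_r$ is smooth near each $W(x,t_0)$. Define the tensor $B=Dq(W)$ on $\mathcal N_{t_0}$. Since $q$ is concave on $\Gamma$ and homogeneous of degree one, continuity gives
$$D^2q(W)\le0,\qquad\operatorname{tr}(BW)=q(W)=0,\qquad\operatorname{tr}(BA)\ge q(A)>0\quad\text{for all }A\in\Gamma. \tag{4.9}$$
In particular, $B\ge0$ and $B\neq0$. By $O(n)$-invariance of $q$, $B$ is a scalar on each eigenspace of $W$.

Apply (3.2) with $G=q$, rescale, and pass to the limit. Near $(x,t_0)$ we have $q(W)=0$ for $t\le t_0$. So at time $t_0$,
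$$0=\Box q(W)=-\sum_iD^2q(W)(\nabla_iW,\nabla_iW).$$
The form $D^2q(W)$ is semidefinite, so each $\nabla_iW$ lies in its kernel. Hence
$$\nabla_iB=D^2q(W)(\nabla_iW,\cdot)=0 .$$
That is, $B$ is parallel. We next show that $WB=0$.

*Case $a>0$.* The eigenspaces of $B$ are parallel distributions, so the curvature tensor preserves them. Let $e_i,e_l$ be unit eigenvectors of $W$ lying in different eigenspaces of $B$. Their sectional curvature vanishes, and the Gauss equation gives $a^2W_{ii}W_{ll}=0$. So at each point the range of $W$ lies in a single eigenspace of $B$, say with eigenvalue $\beta$. Then $0=\operatorname{tr}(BW)=\beta\operatorname{tr}W$. By Lemma 2.1(a), either $\beta=0$ or $W=0$. In both cases $WB=0$.

*Case $a=0$.* In orthonormal linear coordinates on the plane $\mathcal N_{t_0}$, the matrix $B$ is constant and $W$ is a constant multiple of $D^2w$. Thus $\operatorname{tr}(BD^2w)=0$. This equation is elliptic on each affine subspace parallel to the range of $B$. The second derivatives of $w(\cdot,t_0)$ are bounded solutions of it, so by Liouville's theorem they are constant on those subspaces. Hence $\partial_ew(\cdot,t_0)$ is affine for each $e\in\operatorname{range}B$. By (4.3) it is constant. So again $WB=0$.

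Let $m=\dim\ker B$. Then $W$ has rank at most $m$. By (4.9), the orthogonal projection onto $\ker B$ is not in $\Gamma$, so $E_m\notin\Gamma$. Lemma 2.1(c) shows that $W$ has no negative eigenvalue. Thus $w(\cdot,t_0)$ is convex.

Finally, $0\ne\operatorname{range}B\subset\ker W$, and $B$ is a scalar on $\ker W$. So $\ker W=\operatorname{range}B$. This distribution is parallel, and the second fundamental form $aW$ vanishes on it. It is therefore a fixed subspace of $\mathbb R^{n+1}$. Its projection to $\mathbb R^n$ is $\ker D^2w(x,t_0)$, which proves the claim.

### Step 5. The limit is self-similar

By Step 4, $w(\cdot,0)$ is convex, and it vanishes at the origin. For $\ell\ge1$, the function
$$w^\ell(x,t)=\ell^{-1}w(\ell x,\ell^2t)$$
also satisfies (4.1). Convexity gives $w^\ell(\cdot,0)\ge w(\cdot,0)$. By comparison, $w^\ell\ge w$ on $\mathbb R^n\times[0,1]$.

On the other hand, (4.2) gives $w^\ell(0,1)\le1=w(0,1)$. By the strong maximum principle, $w^\ell=w$ for $t\le1$. So $w(\cdot,0)$ is homogeneous of degree one, and
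$$w(x,t)=\sqrt t\,w(x/\sqrt t,1)\qquad(0<t\le1). \tag{4.10}$$

In particular, $w(\cdot,0)$ is Lipschitz. For $t\le1$, the convex function $w(\cdot,t)$ differs from $w(\cdot,0)$ by a bounded amount, so it has the same Lipschitz bound.

### Step 6. The contradiction

Let $r=r(1)$, and let $m\ge1$ be the rank of $W(0,1)$. By Step 4, after a rotation of $\mathbb R^n$,
$$w(x,1)=\varphi(x')+\text{a linear function},\qquad x'=(x_1,\dots,x_m),\qquad D^2\varphi>0 .$$
The map $D\varphi$ is injective and bounded, so $\int_{\mathbb R^m}\det D^2\varphi<\infty$. By (4.10), for every $\epsilon>0$,
$$\int_{|x'|>\epsilon}\det D^2_{x'}w(x,t)\,dx'=\int_{|x'|>\epsilon/\sqrt t}\det D^2\varphi\,dx'\longrightarrow0\qquad(t\to0).$$

The tensor $W(x,t)$ has exactly $m$ nonzero eigenvalues, and they are uniformly comparable to those of $D^2_{x'}w(x,t)$. So their product tends to zero in $\gamma$-measure as $t\to0$. Also, integration by parts and the Lipschitz bound give
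$$\sup_{0<t\le1}\int\operatorname{tr}W(x,t)\,d\gamma\le C\sup_{0<t\le1}\int\sum_iw_{ii}(x,t)\,d\gamma<\infty .$$
By (4.8) and Lemma 2.1(e), it follows that $S_r(W(\cdot,t))\to0$ in $\gamma$-measure.

Since $S_r(W)^{1/r}\le C\operatorname{tr}W$, the functions $S_r(W(\cdot,t))^{1/(2r)}$ are bounded in $L^2(\gamma)$. Hence they tend to zero in $L^1(\gamma)$. Now (4.7) gives $S_r(W(0,1))=0$, which contradicts the definition of $r$. This proves Proposition 3.1. ∎

## 5. Hessian equations and boundaries

**Proposition 5.1.** *Let $U\in C_c^\infty(\mathbb R^n)$ with $|DU|\le R$. Suppose that (H) holds with $h=D^2U$ and $\Sigma=\{|D^2U|>K\}$. Then $[DU]_{C^\alpha(\mathbb R^n)}\le C$, with $\alpha$ and $C$ as in Proposition 3.1.*

*Proof.* This is the linear case of the preceding argument. Let $U(\cdot,t)=e^{t\Delta}U$ and $\zeta=e^{t\Delta}\zeta_0$ for $t\le T=1$. Put
$$h=D^2U,\qquad s(t)=\sup_x\big(U(x,t)-U(x,0)\big).$$
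The supremum is attained when it is positive, since the difference tends to zero at infinity.

The bounds (3.1) are standard heat kernel estimates. Identity (3.2) holds without the term containing $|h|^2$. The first two statements in (3.3) follow from Jensen's inequality, and the other two follow from (3.2). Lemma 3.2 follows from the Gaussian form of the kernel. The proof of Lemma 3.3 applies with $\chi$ replaced by $1$ and $\nu$ replaced by $DU$.

In Section 4, translate the extremal point to the origin, and take $V_j=U_j$ and $d_j=s_j(t_j)$. The limit $w$ solves the heat equation, so (4.1) holds with $a$ and $v$ replaced by $0$, and $W=D^2w$. The touching inequality in Step 2 becomes $D^2U_j(0,t_j)\le D^2U_j(0,0)$. The monotonicity formula in Step 3 becomes Jensen's inequality for the convex function $\Phi_r$. Steps 4–6 are unchanged. ∎

**Proof of Theorem 3(ii).** We extend $u$ across $\partial\Omega$, keeping it admissible in a collar of fixed width.

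*The extension.* Use collar coordinates $(y,d)$, where $y\in\partial\Omega$ and $d$ is the signed distance, positive outside $\Omega$. On $\partial\Omega$, put $\phi=u$ and $b_0=\partial_du$. Then $\|\phi\|_{C^2}+\|b_0\|_{C^1}\le C$.

Mollifying $b_0$ at scale $\tau$ gives a function $b(y,\tau)$ with
$$b(\cdot,0)=b_0,\qquad|D_{y,\tau}b|\le C,\qquad|D^2_{y,\tau}b|\le C/\tau .$$
Let $U=u$ in $\bar\Omega$, and
$$U(y,d)=\phi(y)+d\,b(y,A_1d)+\tfrac12A_2d^2\qquad(0<d\le d_0).$$
The first derivatives of $U$ at $(y,d)$ differ from those of $u$ at $(y,0)$ by $O((A_1+A_2)d)$. The second derivatives in these coordinates satisfy
$$U_{yy}=\phi_{yy}+O(1/A_1),\qquad U_{yd}=O(1),\qquad U_{dd}=A_2+O(A_1).$$

Given $\epsilon>0$, choose $A_1$ large, then $A_2$ large, and then $d_0$ small. We obtain
$$|DU(y,d)-Du(y)|\le\epsilon,\qquad D^2u(y)-\epsilon I\le D^2U(y,d)\le C_\epsilon I .$$
The matrices $h[u](y)$, $y\in\partial\Omega$, lie in a compact subset of $\Gamma$ determined by the data. So for a fixed small $\epsilon$, the function $U$ is admissible in the collar, with $\lambda/2\le P(h[U])\le C$. It is $C^{1,1}$ across $\partial\Omega$.

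*Cutting off and smoothing.* Multiply $U$ by a cutoff that equals $1$ on $\Omega\cup\{d\le d_0/2\}$ and vanishes near $d=d_0$, and extend by zero. Since $D^2u$ is continuous on $\bar\Omega$, we have $|D^2U|\le K$ almost everywhere outside some compact set $\Omega'\subset\Omega$. Here $K$ depends only on the data.

Let $U_\tau$ be the mollification of $U$ at scale $\tau$. Near $\Omega'$, $U_\tau\to U$ in $C^2$. Elsewhere, $|D^2U_\tau|\le K$, and $h[U_\tau]$ differs by $o(1)$ from the mollification of $h[U]$, because $DU$ is uniformly continuous. By concavity of $F$, for all small $\tau$,
$$h[U_\tau]\in\Gamma,\qquad\lambda/4\le P(h[U_\tau])\le C\qquad\text{on }\Omega\cup\{d\le d_0/4\}.$$
Also $\{|h[U_\tau]|>K\}\subset\Omega$. So (H) holds with $\delta=d_0/4$ and with constants depending only on the data.

In the Hessian case, apply Proposition 5.1 and let $\tau\to0$.

*Closing up the graph.* In the curvature case, fix $\ell$ so large that $\ell+x\cdot DU_\tau-U_\tau\ge1$. Fix a smooth convex body in $\{x_{n+1}\ge0\}$ with two properties: it contains the unit ball about $(0,\ell)$, and its boundary contains a flat disc in $\{x_{n+1}=0\}$ whose interior contains the supports of the $U_\tau$. Replace this disc by the graph of $U_\tau$.

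The result is a smooth immersed sphere whose support function with respect to $(0,\ell)$ is at least $c>0$. Its radial projection is a covering of $\mathbb S^n$, hence a diffeomorphism. So it is $R$-star-shaped about $(0,\ell)$, with $R$ controlled. Apply Proposition 3.1 and let $\tau\to0$. ∎

## 6. Proof of Theorems 1 and 2

Let $M$ be the closed hypersurface of Theorem 1, or the graph in the curvature case of Theorem 2 with its downward normal. Write the equation as
$$F(h)=\psi(X,\nu),\qquad\psi=f^{1/N}.$$

Let $A,B\ge1$ be constants to be chosen. Below, $C$ is independent of $A$ and $B$, the constant $C_A$ may depend on $A$, and $C_*$ may depend on both.

By Theorem 3, $\nu$ is uniformly Hölder continuous. Extending it to $\mathbb R^{n+1}$ and mollifying, we find a vector field $\bar\nu$ such that
$$\|\bar\nu\|_{C^2}\le C_A,\qquad |Y|\le1/A\ \text{ on }M,\qquad\text{where }Y:=\nu-\bar\nu(X). \tag{6.1}$$
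This is the only use of Theorem 3.

Let $\kappa_1\ge\dots\ge\kappa_n$, so that $|\kappa_i|\le n\kappa_1$. Consider
$$G=\log\kappa_1+\frac A2|Y|^2+\frac B2|X|^2 .$$
It suffices to bound $\kappa_1$ at a maximum point of $G$. We may assume that this point is interior and that $\kappa_1\ge1$ there. Take a principal orthonormal frame at the point and extend it by radial parallel transport. We may replace $\kappa_1$ by $h_{11}$ in $G$. Put
$$\mathcal L=\sum_iF_i\nabla_i\nabla_i,\qquad Q=\sum_iF_i\kappa_i^2,\qquad z_i=h_{11i}/\kappa_1 .$$
Lemma 2.1(b) gives
$$Q\ge F_1\kappa_1^2\ge c\,\kappa_1. \tag{6.2}$$

**The auxiliary terms.** We have
$$\nabla_iY=\kappa_ie_i-D\bar\nu(e_i),$$
$$\nabla_i\nabla_iY=\sum_lh_{iil}e_l-\kappa_i^2\nu-D^2\bar\nu(e_i,e_i)+\kappa_iD\bar\nu(\nu).$$
Also $\sum_iF_i\kappa_i=\psi$ and $\sum_iF_ih_{iil}=\nabla_l\psi=O(\kappa_1)$. Using (6.1) and $\mathcal F\ge1$, we get
$$\mathcal L\big(\tfrac A2|Y|^2\big)\ge\big(\tfrac A2-1\big)Q-C\kappa_1-C_A\mathcal F,\qquad\mathcal L\big(\tfrac B2|X|^2\big)\ge B\mathcal F-C_* . \tag{6.3}$$

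The condition $\nabla G=0$ reads $z_i=-A\langle Y,\nabla_iY\rangle-B\langle X,e_i\rangle$. By (6.1),
$$|z_i|\le|\kappa_i|+C_* . \tag{6.4}$$
The essential point is that the coefficient of $|\kappa_i|$ does not depend on $A$.

**The main term.** Differentiate the equation twice, and use the identity $h_{11ii}=h_{ii11}+\kappa_1^2\kappa_i-\kappa_1\kappa_i^2$. This gives
$$\mathcal L\log h_{11}=\frac{\nabla_1\nabla_1\psi}{\kappa_1}+\mathcal E+\psi\kappa_1-Q-\sum_iF_iz_i^2,\qquad\mathcal E:=-\frac{D^2F(\nabla_1h,\nabla_1h)}{\kappa_1}.$$
By the Codazzi equations and (6.4),
$$\frac{\nabla_1\nabla_1\psi}{\kappa_1}\ge-C\kappa_1-C|z|\ge-C\kappa_1-C_*.$$
Adding (6.3), we find
$$0\ge\mathcal LG\ge\big(\tfrac A2-2\big)Q-C\kappa_1+(B-C_A)\mathcal F-C_*+\mathcal E-\sum_iF_iz_i^2 .$$
By (6.2), we can fix $A$ so that $(\frac A2-2)Q-C\kappa_1\ge4Q$. Then fix $B\ge C_A$. We obtain
$$0\ge4Q-C_*+\mathcal E-\sum_iF_iz_i^2 . \tag{6.5}$$

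**The third-order terms.** We split the indices as in [CW, SUW]. Let
$$J=\{i:F_i>4F_1\text{ and }\kappa_i\ge-\kappa_1/2\}.$$
The standard formula for the second derivative of a function of eigenvalues, together with concavity and the Codazzi equations, gives
$$\mathcal E\ge2\kappa_1\sum_{i\in J}\frac{F_i-F_1}{\kappa_1-\kappa_i}\,z_i^2\ge\sum_{i\in J}F_iz_i^2 .$$

If $i\notin J$, then $F_i\le4F_1$ or $|\kappa_i|\ge\kappa_1/2$. In either case $F_i\kappa_1^2\le4Q$. So (6.4) gives
$$\sum_{i\notin J}F_iz_i^2\le2Q+C_*\kappa_1^{-2}Q .$$
Now (6.5) yields
$$(2-C_*\kappa_1^{-2})\,Q\le C_* .$$
By (6.2), $\kappa_1\le C_*$. This proves Theorem 1 and the curvature case of Theorem 2.

**The Hessian case.** Take $h=D^2u$, $X=x$ and $Y=Du-\bar\nu(x)$, where $\bar\nu$ approximates $Du$ as in (6.1). Then
$$\partial_iY=\kappa_ie_i-\partial_i\bar\nu,\qquad|\mathcal LY|\le C\kappa_1+C_A\mathcal F,\qquad h_{11ii}=h_{ii11}.$$
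So (6.2)–(6.5) hold again, and the conclusion follows in the same way. ∎

## 7. Existence

**Proof of Corollary 4.** We use the continuity method, as in [CNS2, GRW]. Fix $r_0\in(r_1,r_2)$. For $\tau\in[0,1]$, consider
$$F(h)=\psi:=\tau f^{1/N}+(1-\tau)\,r_0|X|^{-2}$$
for admissible radial graphs in the closed annulus. At $\tau=0$, the sphere of radius $r_0$ is a solution.

*Openness.* For $\tau<1$, the function $\psi^N$ satisfies the three hypotheses strictly. By comparison with spheres, a solution cannot touch the boundary of the annulus. Write the equation as $\rho F(h)=\rho\psi$, with unknown $\log\rho$. The left side is invariant under dilations, and $\partial_\rho(\rho\psi)<0$. So the linearized operator is invertible by the maximum principle.

*Gradient estimate.* Let $\chi=\langle X,\nu\rangle$, and consider a maximum point of $-\log\chi-\frac\beta2|X|^2$. In a principal frame there,
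$$(\kappa_i+\beta\chi)\langle X,e_i\rangle=0\quad\text{for every }i.$$
So whenever $\langle X,e_i\rangle\ne0$ we have $\kappa_i=-\beta\chi<0$, and then $F_i\ge\theta\mathcal F$ by Lemma 2.1(d). Since $\psi+d_X\psi(X)\le0$,
$$\mathcal L\chi=\psi+d_X\psi(X)-\chi\,d_X\psi(\nu)-\beta\chi\,d_\nu\psi(X^\top)-\chi Q\le C(1+\beta)\chi .$$
The second-order condition at the maximum point therefore gives
$$0\ge-C(1+\beta)+\big(\theta\beta^2|X^\top|^2-\beta\big)\mathcal F .$$
For a fixed large $\beta$, this forces $|X^\top|\le r_1/2$, so $\chi\ge r_1/2$ at that point. Hence all solutions are $R$-star-shaped, with $R$ independent of $\tau$.

*Closedness.* By Theorem 1, $\kappa$ stays in a compact subset of $\Gamma$. The Evans–Krylov and Schauder estimates give uniform bounds of all orders. So the equation is solvable for every $\tau<1$. A subsequential limit as $\tau\to1$ solves the original equation. ∎

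**Proof of Corollary 5.** Fix $0<c\le\min_{\bar\Omega}f(x,\underline u,\underline\nu)$, where $\underline\nu$ is the normal of the graph of $\underline u$. Use the right-hand sides $\tau f+(1-\tau)c$ for $\tau\in[0,1]$. The function $\underline u$ is a subsolution for each of them.

Dong proves the following two facts for every $p$.

1. The problem is solvable when the right-hand side does not depend on $\nu$ [D2, Theorem 1.5]. This covers $\tau=0$.
2. Admissible solutions satisfy a priori bounds for $\|u\|_{C^1(\bar\Omega)}$ and $\sup_{\partial\Omega}|D^2u|$ [D2, Section 5 and Theorem 4.1].

The restriction $p\ge n/2$ enters his existence theorem only through the global second derivative estimate. Theorem 2 supplies that estimate for every $p$. The Evans–Krylov and Schauder estimates up to the boundary then show that the set of solvable $\tau$ is closed. It is open because $f_z\ge0$ makes the linearized operator invertible. Uniqueness follows from the comparison principle. ∎
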